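\documentclass[12pt, reqno]{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\ZC}{\mathcal{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\begin{document}

\title[Universal braiding]{Universal braiding for anyons of non--integral squared dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a simple object of a unitary braided fusion category whose squared dimension is not an integer is universal for quantum computation by braiding alone, on encoded qubits. For this we show that the braid group images of such an object are not all virtually abelian, and that this already forces universality. We also prove that every braided fusion category with property F is weakly integral, which is one of the two implications in the conjecture of Naidu and Rowell.
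\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

An object $X$ of a braided fusion category gives, for every $n$, a representation $\rho_n$ of the braid group $B_n$ on $X^{\otimes n}$. When the category is unitary and $X$ is simple, these representations describe the exchange of $n$ anyons of type $X$, and Kitaev and Freedman proposed to use them as the gates of a quantum computer \cite{ki, fklw}. Whether this is possible depends on the size of the closure of $\rho_n(B_n)$.

\smallbreak

The basic example is the Jones representation at a root of unity. Jones \cite{jo} found the cases with finite image. Freedman, Larsen and Wang proved universality at a fifth root of unity \cite{flw1}, and then density for the remaining unitary Jones representations \cite{flw2}. Similar theorems hold for other quantum groups \cite{lrw} and for other values of the parameter \cite{ku1}. These proofs treat one family at a time and need explicit knowledge of the braiding.

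\smallbreak

The examples suggest that a single number decides the question, namely the Frobenius--Perron dimension $\varphi(X)$. A braided fusion category has \emph{property F} if all its braid group images are finite. Naidu and Rowell \cite{nr} conjectured that this happens exactly when the category is \emph{weakly integral}, that is, when $\varphi(X)^2\in\mathbb{Z}$ for every simple $X$. In the unitary case it is further conjectured that an anyon with $\varphi(X)^2\notin\mathbb{Z}$ is universal by braiding alone, see \cite{ro, rw}. The general results have mostly concerned finiteness: it is known for twisted doubles of finite groups \cite{erw} and for all weakly group--theoretical categories \cite{gn}.

\smallbreak

Our aim is to settle the non--integral side of these conjectures. We prove that property F implies weak integrality, with no assumption of unitarity or non--degeneracy (Theorem \ref{integral}). In a unitary category we prove that either all the groups $\rho_n(B_n)$ are virtually abelian or $X$ is universal (Theorem \ref{dichotomy}). Here universal means that qubits can be encoded in blocks of a fixed number of anyons, in such a way that every two--qubit gate is a limit of braids and has no leakage. Our main result is that \emph{every anyon with $\varphi(X)^2\notin\mathbb{Z}$ is universal} (Theorem \ref{main}). To our knowledge this was known only for particular families. We do not prove the converse implication, that weakly integral categories have property F.

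\smallbreak

The method comes from the work of Flores, Juyumaya and Lambropoulou \cite{fjl} on a framization of the Hecke algebra of type $\mathtt B$. They compute a Markov trace by removing one strand at a time with relative traces, cf.\ also \cite{cp}, and they use the conjugated loop elements $b_k$, which are well adapted to this. Moreover, the behaviour of their loop generator is governed by an idempotent in the framing of its strand. We do not use their algebra, but we use both devices. Relative traces of the elements $b_k$ evaluate the Frobenius--Perron trace as an invariant of closed braids in the solid torus. The role of the framing is played by the total charge of a cable, and loops governed by it become controlled gates.

\smallbreak

Several other ideas are borrowed. Lemma \ref{decay} is a form of the Pimsner--Popa inequality \cite{pp}. The averaging in Lemma \ref{ergodic} follows the ergodic theory of $B_\infty$ of Gohm and K\"ostler \cite{gk}, which Conti and Lechner \cite{cl} applied to unitary Yang--Baxter operators; see \cite{gr} for recent work on such operators. Proposition \ref{indicator} is an identity for generalized Frobenius--Schur indicators in the spirit of \cite{ns}. Weaving a cable of anyons as a control goes back to \cite{bhzs}, and our use of eigenvectors in auxiliary registers is the usual phase kickback. The Hodge structures of Godfard \cite{go} give another approach to the Galois conjugates of these representations, which is not used here.

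\smallbreak

Here is the plan. Section 1 fixes the notation. Section 2 studies the fixed points of the loop elements, and Section 3 the Frobenius--Perron trace. These are combined in Section 4 to obtain weak integrality. Section 5 gives an algebraic criterion for universality, and Section 6 shows that it is met unless the images are virtually abelian. The results on universality are deduced in Section 7.

\section{Notation and background}

Our general reference is \cite{egno}. The following conventions hold throughout.
\begin{enumerate}
\item[--] Fusion categories are strict and defined over $\mathbb{C}$. The letters $a,e,w,x,y,z$ denote simple objects, and sums over them run over isomorphism classes.
\item[--] We write $\varphi$ for the Frobenius--Perron dimension, and $\Phi(\C)=\sum_x\varphi(x)^2$.
\item[--] The braiding $c_{U,V}$ is drawn with $U$ over $V$, and $M_{U,V}=c_{V,U}c_{U,V}$. The objects $U$ and $V$ \emph{centralize} each other if $M_{U,V}=1$. An object is \emph{transparent} if it centralizes all objects. The transparent objects form a symmetric fusion subcategory $\C'$.
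\item[--] An object $X$ \emph{generates} $\C$ if every simple object is a summand of some $X^{\otimes k}$ with $k\geq 1$. Every non--zero object generates a fusion subcategory in this sense.
\item[--] A vector of $\Hom(\one,U\otimes V\otimes W)$ has \emph{charge $a$ on $V$} if it is fixed by the projection of $V$ onto its $a$--isotypic part.
\end{enumerate}

\subsection{\it Braid groups of type $\mathtt{B}$}

The braid group of type $\mathtt{B}_N$ consists of the braids on one fixed strand, placed on the left, and $N$ moving strands. It is generated by the crossings $\sigma_1,\dots,\sigma_{N-1}$ of the moving strands and by the loop $b_1$ of the first moving strand around the fixed one. As in \cite{fjl}, set
$$
b_k=\sigma_{k-1}\cdots\sigma_1\,b_1\,\sigma_1^{-1}\cdots\sigma_{k-1}^{-1},\qquad\text{and put}\quad p_k=b_1b_2\cdots b_k .
$$
The elements $b_1,\dots,b_N$ freely generate a normal subgroup $F_N$, and
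\begin{equation}\label{artin}
\sigma_ib_i=b_{i+1}\sigma_i,\qquad \sigma_ib_ib_{i+1}=b_ib_{i+1}\sigma_i,\qquad \sigma_ib_k=b_k\sigma_i\quad (k\neq i,i+1).
\end{equation}
In particular, conjugation by $\sigma_1\cdots\sigma_k$ sends $b_j$ to $b_{j+1}$ for all $j\leq k$.

Colour the fixed strand by $U$ and the moving strands by $Y_1,Y_2,\dots$, and let $Y=Y_1\otimes\dots\otimes Y_k$. Then $p_k$ acts as $M_{U,Y}$, and $b_{k+1}$ acts as
\begin{equation}\label{loop}
(M_{U,Y}\otimes 1)^{-1}M_{U,Y\otimes Y_{k+1}}=(c_{U,Y}^{-1}\otimes 1)(1\otimes M_{U,Y_{k+1}})(c_{U,Y}\otimes 1).
\end{equation}

\subsection{\it Ribbon categories and relative traces}

Let $\C$ be a ribbon fusion category, with trace $\Tr$, dimension $d$ and twist $\theta$, and let $\dim\C=\sum_xd(x)^2$. Closing the last strand defines the \emph{relative trace} $\tr:\End(Y\otimes V)\to\End(Y)$. It is a map of $\End(Y)$--bimodules, and it satisfies $\Tr\circ\tr=\Tr$ and $\tr(1\otimes c_{w,w})=\theta_w$. We set
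$$
S_{xy}=\Tr(M_{x,y}),\qquad h_x(y)=S_{xy}/d(x),
$$
so that $\tr(M_{x,y})=h_x(y)$. We need the following known facts.
\begin{enumerate}
\item[(C1)] The number $\Phi(\C)$ is an algebraic integer. If it lies in $\mathbb{Z}$, then so does $\varphi(x)^2$ for every $x$ \cite[Proposition 8.27]{eno}.
\item[(C2)] Each $h_x$ is a character of the Grothendieck ring. The sum $\sum_yd(y)h_x(y)$ equals $\dim\C$ if $x$ is transparent, and $0$ otherwise \cite[Section 2]{mu3}.
\item[(C3)] The Drinfeld centre $\ZC(\C)$ is modular and contains $\C$ as a ribbon subcategory \cite{mu2}. In a modular category the $h_x$ are all the characters of the Grothendieck ring.
\item[(C4)] The twist has finite order \cite[Section 8.18]{egno}. The full twist on $Y_1\otimes\dots\otimes Y_n$ acts as $\theta_{Y_1\otimes\dots\otimes Y_n}(\theta_{Y_1}\otimes\dots\otimes\theta_{Y_n})^{-1}$.
\item[(C5)] A symmetric fusion category $\E$ is equivalent, as a fusion category, to ${\rm Rep}(G)$ for a finite group $G$ \cite{de}. Hence $\dim\E=\Phi(\E)=|G|$. Moreover $\ZC(\E)$ has property F \cite{erw}.
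\item[(C6)] Every braided fusion category receives a faithful braided tensor functor from a ribbon fusion category, its sphericalization, and every simple object lifts to a simple object \cite[Remark 3.1 and Proposition 5.14]{eno}.
\end{enumerate}
A unitary category is always given its canonical ribbon structure, for which $d=\varphi$.

\begin{lemma}\label{hereditary}
Suppose that $X$ generates $\C$ and that all the groups $\rho_n(B_n)$ are finite (resp.\ virtually abelian). Then, for any objects $Y_1,\dots,Y_n$, the colour--preserving braids act on $Y_1\otimes\dots\otimes Y_n$ through a finite (resp.\ virtually abelian) group.
\end{lemma}

\begin{proof}
It is enough to treat pure braids. By naturality their action is a direct sum of actions with simple colours. A simple object is a summand of a power of $X$, so each of these is a subrepresentation of the action of cabled pure braids on a power of $X$.
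\end{proof}

\section{Fixed points of the loop elements}

We show in this section that the loops around a non--transparent strand have few common fixed points, and that these fixed points control the averages
$$
\overline{p}_N=\frac1N(p_1+\dots+p_N)\in\mathbb{C}[F_N].
$$

\begin{lemma}\label{decay}
Let $w$ be a simple object of a braided fusion category, and let $Z$ be an object with $M_{w,Z}\neq 1$. Let $K_N\subseteq w\otimes Z^{\otimes N}$ be the intersection of the kernels of $b_1-1,\dots,b_N-1$. Then
$$
\varphi(K_N)\leq\varphi(w)\,\varphi(Z)^N\bigl(1-\varphi(Z)^{-2}\bigr)^N .
$$
\end{lemma}

\begin{proof}
Put $Y=Z^{\otimes N}$ and $q=M_{w,Z}-1$, and let $K\subseteq Y\otimes w$ be the image of $K_N$ under $c_{w,Y}$. By (\ref{loop}), $K_{N+1}$ is isomorphic to the kernel of the restriction $f$ of $1_Y\otimes q$ to $K\otimes Z$.

The morphism $q^\sharp=(q\otimes 1)(1\otimes{\rm coev}_Z):w\to w\otimes Z\otimes Z^*$ is non--zero. As $w$ is simple, $q^\sharp$ is a monomorphism, and so is $1_Y\otimes q^\sharp$. The restriction of the latter to $K$ is $(f\otimes 1)(1\otimes{\rm coev}_Z)$, which takes values in $\im(f)\otimes Z^*$. Therefore $\varphi(K)\leq\varphi(\im f)\varphi(Z)$, and
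$$
\varphi(K_{N+1})=\varphi(K)\varphi(Z)-\varphi(\im f)\leq\varphi(K_N)\varphi(Z)\bigl(1-\varphi(Z)^{-2}\bigr).
$$
The claim follows by induction from $K_0=w$.
\end{proof}

Let $\psi$ be a positive definite function on $F_\infty=\bigcup_NF_N$ with $\psi(1)=1$, extended linearly to the group algebra. Let $\mathcal{H}$ be the Hilbert space obtained from $\mathbb{C}[F_\infty]$ with the form $\langle f,f'\rangle=\psi(f^*f')$, and let $\Omega$ be the class of $1$. The group $F_\infty$ acts on $\mathcal{H}$ by left multiplication. Denote by $\epsilon_N(\psi)$ the squared norm of the projection of $\Omega$ onto the $F_N$--fixed vectors.

\begin{lemma}\label{ergodic}
If $\psi$ is invariant under conjugation by all the $\sigma_i$, then $\psi(\overline{p}_N^{\,*}\,\overline{p}_N)$ converges, and its limit is at most $\inf_N\epsilon_N(\psi)$.
\end{lemma}

\begin{proof}
Conjugation by $\sigma_i$ defines a unitary operator $\Sigma_i$ on $\mathcal{H}$. The products $\Sigma_1\cdots\Sigma_k$ converge strongly to the isometry $\Sigma$ induced by the shift $b_j\mapsto b_{j+1}$. The isometry $V=b_1\Sigma$ satisfies $V^k=p_k\Sigma^k$, so $V^k\Omega=p_k\Omega$. By the mean ergodic theorem, $\overline{p}_N\Omega$ converges to a vector $\eta$ with $V\eta=\eta$.

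For $k>i$, the element $\sigma_i$ commutes with $p_k$ and with all $b_j$ with $j>k$. Hence $\Sigma_iV^k=V^k$, and so $\Sigma_i\eta=\eta$ for every $i$. It follows that $\Sigma\eta=\eta$, and then $b_1\eta=V\eta=\eta$. Since $b_{k+1}=\Sigma_kb_k\Sigma_k^{-1}$ on $\mathcal{H}$, the vector $\eta$ is fixed by $F_\infty$.

Now $\langle\eta,\overline{p}_N\Omega\rangle=\langle\eta,\Omega\rangle$ for all $N$. Thus $\|\eta\|^2=\langle\eta,\Omega\rangle\leq\|\eta\|\,\epsilon_N(\psi)^{1/2}$ for all $N$. The limit in the statement is $\|\eta\|^2$.
\end{proof}

\section{The Frobenius--Perron trace}

In this section $\C$ is a ribbon fusion category. For $f\in\End(Y)$, let $f_a$ be the operator induced on $\Hom(a,Y)$. We have $\Tr(f)=\sum_ad(a)\,{\rm trace}(f_a)$, and we define
$$
\Tr^\varphi(f)=\sum_a\varphi(a)\,{\rm trace}(f_a).
$$

\subsection{}

The trace $\Tr^\varphi$ need not have the Markov property. However, it is the restriction of a Markov trace of type $\mathtt{B}$, so it can be computed by relative traces. Fix $m\geq 2$ such that $\theta^m=1$ on $\ZC(\C)$, and let
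$$
\delta=\sigma_1\cdots\sigma_{m-1}\sigma_m^2\in B_{m+1}.
$$

\begin{proposition}\label{indicator}
The braid $\delta$ acts on $w^{\otimes m}\otimes z$ with finite order, and
$$
\Tr^\varphi(\delta)=\theta_w^{-1}\,\varphi(z)\,h_z(w).
$$
\end{proposition}

\begin{proof}
The braid $\delta^m$ is the full twist, so the first claim follows from (C4).

By (C3), the complexified Grothendieck ring of $\ZC(\C)$ is a product of copies of $\mathbb{C}$, so every character of a subalgebra extends to it. Hence there is a simple object $o$ of $\ZC(\C)$ such that $h_o=\varphi$ on $\C$. Thus $S_{oa}=d(o)\varphi(a)$ for $a$ in $\C$, and
$$
d(o)\Tr^\varphi(f)=\Tr\bigl(M_{o,Y}(1_o\otimes f)\bigr)\qquad\text{for all } f\in\End(Y).
$$
Conjugation by the half twist turns $\delta$ into $\sigma_m\cdots\sigma_2\sigma_1^2$, acting on $z\otimes w^{\otimes m}$. We add a fixed strand coloured by $o$, and obtain
$$
d(o)\Tr^\varphi(\delta)=\Tr(b_1\cdots b_{m+1}\,\sigma_m\cdots\sigma_2\sigma_1^2).
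$$
For $2\leq k\leq m$ we have $b_{k+1}^j\sigma_k=\sigma_kb_k^j$. So the relative trace over the moving strand $k+1$ gives
$$
\tr\bigl(b_1\cdots b_k\,b_{k+1}^j\,\sigma_k\cdots\sigma_2\sigma_1^2\bigr)=\theta_w\,b_1\cdots b_{k-1}\,b_k^{j+1}\,\sigma_{k-1}\cdots\sigma_2\sigma_1^2 .
$$
After $m-1$ such steps we are left with $\theta_w^{m-1}\Tr(b_1b_2^m\sigma_1^2)$ on $o\otimes z\otimes w$. Here $b_2$ is conjugate to $M_{o,w}\otimes 1$, so $b_2^m=1$ by (C4). Finally,
$$
\Tr(b_1\sigma_1^2)=S_{oz}h_z(w)=d(o)\varphi(z)h_z(w).\qedhere
$$
\end{proof}

\subsection{}

The Galois conjugates of a finite image are again unitarizable. To obtain the same effect for virtually abelian images, we replace eigenvalues by roots of unity. The group $\mu$ of all roots of unity is divisible, so we can fix a homomorphism $r:\mathbb{C}^\times\to\mu$ which is the identity on $\mu$.

\begin{lemma}\label{round}
Let $\pi$ be a finite dimensional unitary representation of a finitely generated group $G$, with virtually abelian image. Then $g\mapsto\sum_\lambda r(\lambda)$, where $\lambda$ runs over the eigenvalues of $\pi(g)$ with multiplicity, is the character of a representation of $G$ with finite image.
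\end{lemma}

\begin{proof}
We may assume that $\pi$ is irreducible. Let $A$ be a normal subgroup of finite index with abelian image. By Clifford theory, $\pi={\rm Ind}_H^G\pi_0$, where $H\supseteq A$ and $A$ acts by scalars in $\pi_0$.

For $h\in H$, a power of $\pi_0(h)$ is scalar. So $\lambda/r(\lambda)$ takes the same value $\nu(h)$ on all the eigenvalues of $\pi_0(h)$. The function $\nu^{\dim\pi_0}=\det\pi_0/r(\det\pi_0)$ is multiplicative, and $\nu$ takes values in the torsion--free group $\ker r$. Hence $\nu$ is a character of $H$. The eigenvalues of $\pi_1=\pi_0\otimes\nu^{-1}$ are the images under $r$ of those of $\pi_0$. The finitely generated group $A$ acts in $\pi_1$ by roots of unity, so $\pi_1$ and ${\rm Ind}_H^G\pi_1$ have finite image.

Each cycle of length $k$ of an element $g$ on $G/H$ contributes to the spectrum of $g$ in ${\rm Ind}_H^G\pi_i$ all the $k$--th roots of the eigenvalues of $\pi_i(h)$, for a conjugate $h\in H$ of $g^k$. Since $r$ maps the $k$--th roots of $\lambda$ bijectively onto those of $r(\lambda)$, the representation ${\rm Ind}_H^G\pi_1$ has the required character.
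\end{proof}

For a field automorphism $\omega$ of $\mathbb{C}$ and an automorphism $f$ of $Y$, define
\begin{equation}\label{psi}
\psi_\omega(f)=\frac{1}{\varphi(Y)}\sum_a\varphi(a)\sum_\lambda\omega(r(\lambda)),
\end{equation}
where $\lambda$ runs over the eigenvalues of $f_a$. Since $\varphi$ is multiplicative, $\psi_\omega(f\otimes 1)=\psi_\omega(1\otimes f)=\psi_\omega(f)$. If $f$ has finite order, then $\varphi(Y)\psi_\omega(f)$ is the value of $\Tr^\varphi(f)$ in the Galois conjugate ribbon category ${}^\omega\C$, which has the same fusion rules as $\C$.

\section{Property F and weak integrality}

We can now prove the first of our results.

\begin{theorem}\label{integral}
Let $X$ be a simple object of a braided fusion category $\C$. Assume that one of the following holds:
\begin{enumerate}
\item[(a)] the groups $\rho_n(B_n)$ are all finite;
\item[(b)] $\C$ is unitary and the groups $\rho_n(B_n)$ are all virtually abelian.
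\end{enumerate}
Then $\varphi(X)^2\in\mathbb{Z}$. In particular, every braided fusion category with property F is weakly integral.
\end{theorem}

\begin{proof}
A faithful braided tensor functor preserves $\varphi$ and the groups $\rho_n(B_n)$. So, by (C6), we may assume that $\C$ is ribbon, and also that it is generated by $X$. By Lemmas \ref{hereditary} and \ref{round}, on every group of colour--preserving braids the function $\psi_\omega$ is a non--negative combination of characters of finite quotients. In particular it is a positive definite class function. We extend it linearly to the group algebra.

Let $Z$ be the direct sum of all the simple objects, and let $w$ be a non--transparent simple object. Colour the fixed strand by $w$ and the moving strands by $Z$. Then $\psi_\omega$ is a function on $F_\infty$ to which Lemma \ref{ergodic} applies. We claim that
\begin{equation}\label{vanish}
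\lim_{N\to\infty}\psi_\omega(\overline{p}_N^{\,*}\,\overline{p}_N)=0 .
\end{equation}
The number $\epsilon_N=\epsilon_N(\psi_\omega)$ is the coefficient of the trivial character in the restriction of $\psi_\omega$ to $F_N$. By (\ref{psi}) it does not depend on $\omega$. By Lemma \ref{ergodic} it is enough to show that $\epsilon_N\to 0$.

\smallbreak
\noindent $\bullet$ In case (a), $\epsilon_N=\varphi(K_N)/\varphi(w\otimes Z^{\otimes N})$, which tends to $0$ by Lemma \ref{decay}.

\smallbreak
\noindent $\bullet$ In case (b), let $t=h_w(Z)/d(Z)$. This is the normalized trace of the unitary $M_{w,Z}\neq 1$, so $|t|\leq 1$ and $t\neq 1$. For $j\leq k$, the braid $p_j^{-1}p_k$ is conjugate to $p_{k-j}$, which acts with finite order. Since $h_w$ is multiplicative, $\psi_{\rm id}(p_j^{-1}p_k)=t^{k-j}$. Therefore
$$
\epsilon_N\leq\psi_{\rm id}(\overline{p}_N^{\,*}\,\overline{p}_N)=O(1/N).
$$

This proves (\ref{vanish}). Now consider $w^{\otimes m}\otimes Z^{\otimes N}$, with the last copy of $w$ as the fixed strand. Let $\gamma$ be the braid $\sigma_1\cdots\sigma_{m-1}$ on $w^{\otimes m}$. By (\ref{vanish}) and the Cauchy--Schwarz inequality, $\psi_\omega(\gamma\,\overline{p}_N)\to 0$.

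On the other hand, $\gamma p_k$ is the braid $\delta$ with last colour $Z^{\otimes k}$. Proposition \ref{indicator}, applied in ${}^\omega\C$, gives
$$
\psi_\omega(\gamma p_k)=\frac{\omega(\theta_w)^{-1}}{\varphi(w)^m}\sum_z\frac{[Z^{\otimes k}:z]}{\varphi(Z)^k}\,\varphi(z)\,\omega(h_z(w)).
$$
Multiplication by $Z$ has a matrix with positive entries. So, by the Perron--Frobenius theorem, $[Z^{\otimes k}:z]/\varphi(Z)^k$ tends to $\varphi(z)/\Phi(\C)$. Comparing the two limits we obtain the first line of
$$
\sum_z\varphi(z)^2\,\omega(h_z(w))=
\begin{cases}
0&\text{if } w\notin\C',\\
\Phi(\C)\,\omega(d(w))&\text{if } w\in\C'.
\end{cases}
$$
The second line holds because $h_z(w)=d(w)$ for transparent $w$. We multiply by $\omega(d(w))$ and sum over $w$. By (C2) the result is
$$
\Phi(\C')\,\omega(\dim\C)=\Phi(\C)\,\omega(\dim\C').
$$
By (C5) it follows that $\omega(\dim\C)=\Phi(\C)$ for every $\omega$. Hence $\Phi(\C)=\dim\C$, and this number is rational. We conclude by (C1).
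\end{proof}

\section{Registers and catalysts}

In this section and the next, $\C$ is a unitary braided fusion category generated by an object $X$, which need not be simple. We also assume:
\begin{equation}\label{nobosons}
\text{the only transparent simple object with twist $1$ is $\one$.}
\end{equation}
This assumption is removed in Section 7.

Let $H_n=\Hom(\one,X^{\otimes n})$. Let $G_n$ be the closure of $\rho_n(B_n)$ in the unitary group of $\End(X^{\otimes n})$, and let $\g_n\subseteq\End(X^{\otimes n})$ be the complex span of its Lie algebra. The spaces $\g_n$ are stable under adjoints and under conjugation by $B_n$. Adding strands on either side maps them into one another.

\subsection{}

A \emph{register} is a non--zero subspace $L$ of some $H_n$. If $L\subseteq H_n$ and $L'\subseteq H_{n'}$ are registers, then so is $L\otimes L'\subseteq H_{n+n'}$. We say that an operator \emph{reduces to $\xi$} on a subspace if it commutes with the orthogonal projection onto that subspace and restricts there to $\xi$.

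\begin{definition}
For a register $L\subseteq H_n$, let $\h(L)$ be the set of all $\xi\in\End(L)$ for which there are a unit vector $\zeta\in H_N$, for some $N\geq 0$, and an element of $\g_{n+N}$ which reduces to $\xi\otimes 1$ on $L\otimes\zeta$. We call $\zeta$ a \emph{catalyst} for $\xi$.
\end{definition}

\begin{lemma}\label{rules}
The following hold.
\begin{enumerate}
\item[(i)] $\h(L)$ is a Lie algebra stable under adjoints, and one catalyst serves for all its elements.
\item[(ii)] $\h(L)\otimes 1\subseteq\h(L\otimes L')$, and $\h$ is compatible with permutations of the factors of a tensor product of registers.
\item[(iii)] If an element of $\h(L)$ reduces to $\xi$ on $L_0\subseteq L$, then $\xi\in\h(L_0)$. If an element of $\h(L\otimes L')$ reduces to $\xi\otimes 1$ on $L\otimes v$, where $0\neq v\in L'$, then $\xi\in\h(L)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By naturality, the braid $c_{X^{\otimes n},X^{\otimes n'}}$ sends $v\otimes v'$ to $v'\otimes v$ for $v\in H_n$ and $v'\in H_{n'}$. So registers and catalysts can be permuted by conjugating with braids, which gives (ii). For the same reason, if $\zeta$ and $\zeta'$ are catalysts for $\xi$ and $\xi'$, then $\zeta\otimes\zeta'$ is a catalyst for both. This gives (i), as $\End(L)$ is finite dimensional. For (iii), use the catalysts $\zeta$ and $v\otimes\zeta$ respectively.
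\end{proof}

By (i), $\h(L)$ is the complexification of a Lie subalgebra of $\mathfrak{u}(L)$. So it is the direct sum of its centre and of its simple ideals, and all of these are stable under adjoints.

The next lemma says that a suitable catalyst removes all leakage of charge between two registers.

\begin{lemma}\label{compress}
Let $P$ be the orthogonal projection of $H_{n+n'}$ onto the register $H_n\otimes H_{n'}$. Then $P\kappa P\in\h(H_n\otimes H_{n'})$ for every $\kappa\in\g_{n+n'}$.
\end{lemma}

\begin{proof}
Add $N$ strands on the right, and regard the cable $X^{\otimes n'}$ as the fixed strand for them. Let $\Gamma$ be the closure of the group generated by $b_1,\dots,b_N$ and by the twist $\theta_{X^{\otimes n'}}$ of the cable. This twist is the product of a braid and of $\theta_X^{\otimes n'}$, which commutes with all pure braids. Hence the compact group $\Gamma$ normalizes $\g_{n+n'+N}$.

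The group $\Gamma$ preserves the decomposition of $H_{n+n'+N}$ by the charge $w$ on the cable, and it acts trivially on the part with $w=\one$. Let $W_N$ be the space of $\Gamma$--fixed vectors in the sum of the other parts. A transparent $w\neq\one$ does not contribute to $W_N$, by (\ref{nobosons}). A non--transparent $w$ does not centralize the generator $X$. Its contribution lies in
$$
\Hom(w,X^{\otimes n'})\otimes\Hom(\one,X^{\otimes n}\otimes K_N),
$$
with $K_N$ as in Lemma \ref{decay} for $Z=X$. Therefore $\dim W_N/\varphi(X)^N\to 0$.

Multiplication by $X$ has an irreducible non--negative matrix. So $\dim H_N/\varphi(X)^N$ has a positive limit along the multiples of its period, and we can choose $N$ with $\dim H_N>\dim H_{n+n'}\cdot\dim W_N$. Then there is a unit vector $\zeta\in H_N$ such that $H_{n+n'}\otimes\zeta$ is orthogonal to $W_N$. The projection $\Pi$ onto the $\Gamma$--fixed vectors now satisfies
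$$
\Pi(v\otimes\zeta)=Pv\otimes\zeta\qquad\text{for all } v\in H_{n+n'}.
$$
Let $\overline{\kappa}=\int_\Gamma g(\kappa\otimes 1)g^{-1}\,dg$, an element of $\g_{n+n'+N}$. For $v\in H_n\otimes H_{n'}$ the vector $v\otimes\zeta$ is fixed by $\Gamma$, so
$$
\overline{\kappa}(v\otimes\zeta)=\Pi(\kappa v\otimes\zeta)=P\kappa v\otimes\zeta .
$$
The same holds for $\kappa^*$. Hence $\overline{\kappa}$ reduces to $P\kappa P\otimes 1$ on $H_n\otimes H_{n'}\otimes\zeta$.
\end{proof}

\subsection{}

Let $H$ be a register and let $\s$ be a simple ideal of $\h(H)$. For a register $L$, we define the space of \emph{controls} of $\s$ by
$$
\J_\s(L)=\{f\in\End(L)\,;\ f\otimes\s\subseteq\h(L\otimes H)\}.
$$

\begin{lemma}\label{controls}
The space $\J_\s(L)$ is a unital associative $*$--algebra and a Lie ideal of $\h(L)$. If it is commutative, then it is central in $\h(L)$.
\end{lemma}

\begin{proof}
Write $\J=\J_\s(L)$. Clearly $\J$ is stable under adjoints and contains $1$. A non--zero self--adjoint element of $\s$ has an eigenvector with non--zero eigenvalue, so $\J\subseteq\h(L)$ by Lemma \ref{rules} (iii). The identity $[f'\otimes 1,f\otimes\xi]=[f',f]\otimes\xi$ shows that $\J$ is a Lie ideal of $\h(L)$.

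We also have $[f\otimes\xi,f\otimes\eta]=f^2\otimes[\xi,\eta]$. As $[\s,\s]=\s$, the space $\J$ is closed under squares. Being closed under squares and commutators, it is closed under products. If $\J$ is commutative, it is spanned by idempotents, so all its derivations vanish.
\end{proof}

\begin{lemma}\label{split}
Let $\h(H)=\mathfrak{z}\oplus\bigoplus_\s\s$ be the decomposition into centre and simple ideals. Suppose that $\kappa\in\h(L\otimes H)$ lies in $\End(L)\otimes\h(H)$. Then
$$
\kappa\in\bigl(\h(L)\otimes\mathfrak{z}\bigr)\oplus\bigoplus_\s\bigl(\J_\s(L)\otimes\s\bigr)\subseteq\h(L)\otimes\h(H).
$$
\end{lemma}

\begin{proof}
The elements $\kappa$ as in the statement form a submodule of $\End(L)\otimes\h(H)$ for the adjoint action of $1\otimes\h(H)$. The ideals $\s$ are pairwise non--isomorphic, non--trivial simple modules. So this submodule is the direct sum of the spaces $\J_\s(L)\otimes\s$ and of a subspace of $\End(L)\otimes\mathfrak{z}$.

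Let $\kappa_0$ lie in that subspace. The algebra $\mathfrak{z}$ is diagonal in some orthonormal basis of $H$. For each of its weights $\lambda$, Lemma \ref{rules} (iii) gives $(1\otimes\lambda)(\kappa_0)\in\h(L)$. The weights span the dual of $\mathfrak{z}$, so $\kappa_0\in\h(L)\otimes\mathfrak{z}$.
\end{proof}

We close the section with our criterion for universality.

\begin{proposition}\label{criterion}
Suppose that some algebra $\J_\s(L)$ is not commutative. Then there are an integer $l$ and a two--dimensional subspace $Q\subseteq H_l$ such that every unitary operator on $Q\otimes Q$ is the restriction of an element of $G_{2l}$.
\end{proposition}

\begin{proof}
The $*$--algebra $\J=\J_\s(L)$ has a simple submodule $L_0\subseteq L$ of dimension at least two. Choose a plane $Q_0\subseteq L_0$. By Burnside's theorem, for every operator on $Q_0$ there is an element of $\J$ which reduces to it.

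By Lemma \ref{rules} (ii), the algebra $\J_\s(L\otimes L)$ contains $\J\otimes 1$ and $1\otimes\J$. Hence it contains $\J\otimes\J$, and so $\h(Q_0\otimes Q_0)=\End(Q_0\otimes Q_0)$. Let $\zeta$ be a common catalyst for this space, and put $Q=Q_0\otimes\zeta\subseteq H_l$.

Let $\xi$ be a skew--adjoint operator on $Q\otimes Q$. Adding a second copy of $\zeta$ and permuting the factors, we find $\kappa\in\g_{2l}$ which reduces to $\xi$. Then $(\kappa-\kappa^*)/2$ also reduces to $\xi$, and it lies in the real Lie algebra of $G_{2l}$. It remains to exponentiate.
\end{proof}

\section{Exchanged charges}

We keep the assumptions of Section 5. An element of $\End(Y\otimes Y')$ has \emph{type $e$} if it is a sum of morphisms
\begin{equation}\label{type}
(1_Y\otimes\beta)(\alpha\otimes 1_{Y'}),\qquad \alpha:Y\to Y\otimes e,\quad\beta:e\otimes Y'\to Y'.
\end{equation}
Applying $1\otimes f\otimes 1$ to the product of two coevaluations gives an isomorphism
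\begin{equation}\label{bend}
\End(Y\otimes Y')\cong\Hom(\one,Y^*\otimes Y\otimes Y'\otimes Y'^*).
\end{equation}
Under it, the elements of type $e$ correspond to the vectors of charge $e$ on $Y'\otimes Y'^*$. So every $f$ is uniquely a sum $\sum_ef_e$ with $f_e$ of type $e$. Adding identity strands on the outer sides does not change the type.

\begin{definition}
A simple object $e$ is \emph{exchanged} if there are $n\geq 2$ and $\xi\in\g_n$ such that $\xi_e\neq 0$ for the splitting $X^{\otimes(n-1)}\otimes X$.
\end{definition}

We distinguish two cases, according to how the exchanged objects braid with each other.

\subsection{\it The symmetric case}

\begin{proposition}\label{symmetric}
Suppose that any two exchanged objects, equal or not, centralize each other. Then every group $\rho_n(B_n)$ is virtually abelian.
\end{proposition}

\begin{proof}
The exchanged objects generate a symmetric fusion subcategory $\E$. Let $T=X\otimes X^*$. This is an object of $\ZC(\C)$, with the half--braiding
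$$
\tau_V=(c_{X,V}\otimes 1)(1\otimes c_{V,X^*}^{-1}):T\otimes V\to V\otimes T,
$$
in which $V$ passes under $X$ and over $X^*$. Let $T_0$ be the largest subobject of $T$ which lies in $\E$. For $V$ in $\E$, the largest subobjects of $T\otimes V$ and $V\otimes T$ which lie in $\E$ are $T_0\otimes V$ and $V\otimes T_0$. So $\tau$ makes $T_0$ an object of $\ZC(\E)$.

Bending the inputs to the right identifies $\End(X^{\otimes n})$ with $\Hom(\one,X^{\otimes n}\otimes X^{*\otimes n})$. Conjugation by $\sigma_i$ becomes $\sigma_i\otimes\sigma_{n-i}^{-1}$. An element of type $e$ becomes a vector of charge $e$ on the innermost pair $X\otimes X^*$.

Now carry the innermost pair to the far right, over the other strands. Then carry the next pair up to it, and so on. This gives an isomorphism
$$
I:\End(X^{\otimes n})\longrightarrow\Hom(\one,T^{\otimes n}),
$$
and $I(\xi_e)$ has charge $e$ on the last factor. The braid just described is the half twist of the strands $X^*$, which turns $\sigma_{n-i}$ into $\sigma_i$, followed by the shuffle in which the strands $X$ pass over the strands $X^*$. Thus, under $I$, conjugation by $\sigma_i$ acts as $\sigma_i$ on an upper layer of strands $X$ and as $\sigma_i^{-1}$ on a lower layer of strands $X^*$. This is $\tau_T$ on the factors $i$ and $i+1$.

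For $\xi\in\g_n$, the charges of $I(\xi)$ on the last factor lie in $\E$. The braid $\sigma_{n-1}^{-1}\cdots\sigma_i^{-1}$ preserves $\g_n$ and moves the $i$--th factor to the last place. It preserves the charge on this factor, because $\tau_V$ is natural in $V$. Therefore $I(\g_n)\subseteq\Hom(\one,T_0^{\otimes n})$.

On this space $B_n$ acts through the braiding of $\ZC(\E)$, hence through a finite group by (C5). So the identity component of $G_n$ acts trivially on its Lie algebra, and it is abelian. It has finite index, because $G_n$ is a compact Lie group.
\end{proof}

\subsection{\it The non--symmetric case}

Put $s(e,a)=S_{ea}/(d(e)d(a))$. This is the normalized trace of the unitary $M_{e,a}$, so $s(e,a)=1$ exactly when $e$ and $a$ centralize each other.

A \emph{split register} is a register $H_{j+j'}$ together with the splitting $X^{\otimes j}\otimes X^{\otimes j'}$ into a left and a right part. On it we define the \emph{framing operator} $t_e$, which multiplies by $s(e,a)$ the vectors of charge $a$ on the right part. These operators are the analogues of the powers of a framing generator in \cite{fjl}, with the matrix $s$ in place of the character table of a cyclic group.

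\begin{lemma}\label{framing}
Let $L$ and $H=H_n$ be split registers, and let $\xi=\sum_x\xi_x\in\g_n$ be decomposed into types for the splitting of $H$. Then
$$
\kappa:=\sum_xt_x\otimes\xi_x\in\h(L\otimes H).
$$
\end{lemma}

\begin{proof}
Let $U$ be the right part of $L$, and let $Y$ and $Y'$ be the two parts of $H$. The operator $M_{U,Y}$ is the image of a braid. So, by Lemma \ref{compress}, it is enough to show that $PM_{U,Y}^{-1}(1\otimes f)M_{U,Y}P=t_x\otimes f$ when $f$ is a morphism (\ref{type}) of type $x$.

By naturality, $(1\otimes\alpha)M_{U,Y}=M_{U,Y\otimes x}(1\otimes\alpha)$. Hence $M_{U,Y}^{-1}(1\otimes f)M_{U,Y}$ is obtained from $1\otimes f$ by inserting, between $\alpha$ and $\beta$, the loop element (\ref{loop}) of $U$ around $x$. Now close the strands $Y\otimes Y'$ by $v$ and $v'^*$, where $v,v'\in H$. We get a closed planar graph with value $\langle v',fv\rangle$, together with the strand $U$. This strand lies above the graph except at one crossing, where it clasps the edge $x$.

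Cut open along this edge, the graph is an endomorphism of the simple object $x$, namely the scalar $\langle v',fv\rangle/d(x)$. So the whole diagram is the endomorphism $\langle v',fv\rangle\tr(M_{U,x})/d(x)$ of $U$. It acts on $L$ as $\langle v',fv\rangle\,t_x$.
\end{proof}

\begin{proposition}\label{nonsymmetric}
Suppose that $e$ and $e'$ are exchanged and that $s(e,e')\neq 1$. Then some algebra $\J_\s(L)$ is not commutative.
\end{proposition}

\begin{proof}
Take an element of some $\g_n$ which exchanges $e$. Embed the two dual objects in (\ref{bend}) in powers of $X$, and add the corresponding identity strands on both sides. We obtain a split register $H$, an element $\xi$ of the corresponding algebra $\g$, and a vector $u\in H$, with the following properties:
\begin{enumerate}
\item[--] $u$ has charge $\one$ on the right part;
\item[--] $\xi_xu$ has charge $x$ on the right part, and it is non--zero whenever $\xi_x\neq 0$;
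\item[--] $\xi_e\neq 0$.
\end{enumerate}
In the same way $e'$ gives a split register $L$, an element $\eta$ and a vector $u'\in L$. Note that $\eta$ acts on $L$ as an element of $\h(L)$.

Call $x$ and $y$ equivalent if $h_x=h_y$. Then $t_x$ depends only on the class $[x]$. Let $\xi_{[x]}$ be the sum of the $\xi_y$ over this class. The non--zero $\xi_{[x]}$ are linearly independent on $H$, as one sees by applying them to $u$, and $\xi_{[e]}\neq 0$. By Lemma \ref{framing}, for every split register $L'$ we have
$$
\kappa_{L'}=\sum_{[x]}t_x\otimes\xi_{[x]}\in\h(L'\otimes H).
$$

Every simple object $a$ is the charge on the right part of some non--zero vector in some $L'$. By Lemma \ref{rules} it follows that $\sum_{[x]}s(x,a)\xi_{[x]}\in\h(H)$ for all $a$. We have $s(x,a)=h_x(a)/d(a)$, and distinct characters are linearly independent. Hence every $\xi_{[x]}$ lies in $\h(H)$. So Lemma \ref{split} applies to $\kappa_{L'}$, and it shows that $t_e\in\h(L')$ for every split register $L'$. Exchanging the roles of $\xi$ and $\eta$, we obtain $t_{e'}\in\h(H)$.

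Suppose that $\J_\s(L)$ is commutative for every simple ideal $\s$ of $\h(H)$, and decompose $\kappa_L$ by Lemma \ref{split}. The component in $\h(L)\otimes\mathfrak{z}$ commutes with $1\otimes t_{e'}$. The other components commute with $\eta\otimes 1$, by Lemma \ref{controls}. Therefore
$$
0=\bigl[\eta\otimes 1,[1\otimes t_{e'},\kappa_L]\bigr]=\sum_x[\eta,t_x]\otimes[t_{e'},\xi_x].
$$
Applied to $u'\otimes u$, this reads
$$
0=\sum_{x,y}\bigl(1-s(x,y)\bigr)\bigl(s(e',x)-1\bigr)\,\eta_yu'\otimes\xi_xu .
$$
The summands have different pairs of charges, so they are mutually orthogonal. The summand with $x=e$ and $y=e'$ is not zero, and this is a contradiction.
\end{proof}

\section{Universal gates from braids}

Now $\C$ is an arbitrary unitary braided fusion category and $X$ is a non--zero object. As before, $G_n$ is the closure of $\rho_n(B_n)$.

\begin{definition}\label{universal}
We say that $X$ is \emph{universal} if there are an integer $l$, an object $A$ and isometries
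$$
\iota_k:(\mathbb{C}^2)^{\otimes k}\longrightarrow\Hom(\one,X^{\otimes kl}\otimes A)\qquad (k\geq 1)
$$
with the following property. For every unitary operator $U$ on $\mathbb{C}^2\otimes\mathbb{C}^2$ there is $g_U\in G_{2l}$ such that
$$
\bigl(1_{X^{\otimes(i-1)l}}\otimes g_U\otimes 1\bigr)\circ\iota_k=\iota_k\circ U_{i,i+1}\qquad\text{for all } 1\leq i<k,
$$
where $U_{i,i+1}$ denotes $U$ acting on the qubits $i$ and $i+1$.
\end{definition}

Thus each qubit occupies $l$ anyons. The object $A$ is never braided and does not depend on $k$.

\begin{theorem}\label{dichotomy}
Exactly one of the following holds:
\begin{enumerate}
\item[(i)] the groups $\rho_n(B_n)$ are all virtually abelian;
\item[(ii)] $X$ is universal.
\end{enumerate}
In case {\rm (ii)}, if the subcategory generated by $X$ satisfies {\rm (\ref{nobosons})}, for instance if it is modular, then one can take $A=\one$ and $\iota_k=\iota_1^{\otimes k}$.
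\end{theorem}

\begin{proof}
In case (i) the groups $G_n$ are virtually abelian. In case (ii) a subgroup of $G_{2l}$ maps onto ${\rm U}(4)$. So the two cases exclude each other.

Suppose that (i) fails. We may assume that $X$ generates $\C$. If (\ref{nobosons}) holds, then Propositions \ref{symmetric}, \ref{nonsymmetric} and \ref{criterion} provide a plane $Q\subseteq H_l$. We take for $\iota_1$ an isometry onto $Q$, and put $\iota_k=\iota_1^{\otimes k}$.

In general, let $\mathcal{S}$ be the Tannakian subcategory of transparent objects with twist $1$, and let $A=\bigoplus_{x\in\mathcal{S}}x^{\oplus d(x)}$. We use the de--equivariantization $\D$ of $\C$ by $\mathcal{S}$, see \cite{mu1} and \cite[Section 4]{dgno}. It is a unitary braided fusion category which satisfies (\ref{nobosons}). It comes with a faithful unitary braided tensor functor $\Lambda:\C\to\D$, such that every object of $\D$ is a summand of some $\Lambda(Y)$, and such that
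\begin{equation}\label{adjoint}
\Hom_\D(\one,\Lambda(Y))\cong\Hom_\C(\one,Y\otimes A)
\end{equation}
naturally in $Y$. So $\Lambda(X)$ generates $\D$, and $\Lambda$ identifies the groups $G_n$ of $X$ with those of $\Lambda(X)$. By the previous case, $\Lambda(X)$ is universal with trivial auxiliary object. The two sides of (\ref{adjoint}) are isomorphic $*$--representations of $\End_\C(Y)$, hence they are unitarily isomorphic. Composing the isometries for $\Lambda(X)$ with such unitaries, for $Y=X^{\otimes kl}$, gives the isometries for $X$.
\end{proof}

Theorems \ref{integral} (b) and \ref{dichotomy} together give our main result.

\begin{theorem}\label{main}
Let $X$ be a simple object of a unitary braided fusion category. If $d(X)^2\notin\mathbb{Z}$, then $X$ is universal.
\end{theorem}

The approximation by braids is efficient.

\begin{corollary}
Let $X$ be as in Theorem \ref{main}, and let $U\in{\rm SU}(4)$. Then $g_U$ can be chosen so that, for every small $\varepsilon>0$, it is within distance $\varepsilon$ of the image of a braid whose length is bounded by a polynomial in $\log(1/\varepsilon)$.
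\end{corollary}

\begin{proof}
Let $G$ be the commutator subgroup of the identity component of $G_{2l}$. It is compact, connected and semisimple. The identity component of the stabilizer of the image of $\iota_2$ maps onto ${\rm U}(4)$. For the encoding constructed above, this stabilizer may be taken in $\D$, where each of its elements acts correctly for all $k$. Passing to commutators, we can therefore choose $g_U\in G$.

The group $\Gamma=\rho_{2l}(B_{2l})\cap G$ is dense in $G$. Choose a finitely generated subgroup of $\Gamma$ whose closure has maximal dimension, and let $G_0$ be the identity component of this closure. By maximality, $G_0$ is normal in $G$ and the image of $\Gamma$ in $G/G_0$ is locally finite. This image is dense, and it is virtually abelian by the Jordan--Schur theorem. Hence $G_0=G$.

The Solovay--Kitaev theorem, in the form given in \cite[Section 2]{ku2}, says that a finite symmetric set which generates a dense subgroup of a connected Lie group with perfect Lie algebra approximates any given element by words of length polynomial in $\log(1/\varepsilon)$. The claim follows.
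\end{proof}

\begin{remark}
For the Jones representations, \cite{flw2} gives more than Theorem \ref{main}, namely density in the special unitary group of each irreducible constituent. This is sometimes taken as the definition of universality, cf.\ \cite{rw}, but it does not follow from $d(X)^2\notin\mathbb{Z}$. Indeed, let $X$ be the exterior product of two Fibonacci objects. Then $B_n$ acts diagonally on $V\otimes V$, where $V$ is a Fibonacci representation. For $\dim V\geq 2$ the constituent ${\rm Sym}^2V$ is irreducible, and the image is not dense there. So an encoding, as in Definition \ref{universal}, is needed in a general statement.
\end{remark}

\begin{remark}
The implication which we leave open is that a weakly integral braided fusion category has property F. By \cite{gn} it would follow from a positive answer to the question of \cite{eno2}, whether every weakly integral fusion category is weakly group--theoretical. By Theorem \ref{integral}, such an answer would now prove the whole conjecture of Naidu and Rowell.
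\end{remark}

\end{document}
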